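# Marvizi–Melrose invariants determine non-resonant analytic billiards with the symmetries of an ellipse

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Marvizi–Melrose invariants of a convex billiard table are the Taylor coefficients at zero of Mather's $\beta$-function. For smooth tables they do not determine the shape. We consider analytic tables with two orthogonal axes of symmetry and a single direction of minimal width. We prove that within this class every table with a non-resonant minor axis is determined by its Marvizi–Melrose invariants. It is therefore determined by its marked length spectrum, and even by the values of $\beta$ on a positive measure set of small KAM rotation numbers. No closeness to an ellipse is assumed.

The proof continues $\beta$ analytically from the rotation number $0$ to the rotation number $1/2$, passing through $i\infty$. Along this path the complexified KAM curves are the free boundaries of a classical obstacle problem. At the end of the path they pinch at the minor axis and reveal its Birkhoff normal form.

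## 1. Introduction

Kac's question [Ka], whether the Laplace spectrum of a planar domain determines its shape, has a counterpart in billiard dynamics which goes back to Guillemin and Melrose [GM]. For a strictly convex table $\Omega$, the *marked length spectrum* records the maximal length of a periodic orbit of each rational rotation number. The same information is carried by Mather's function $\beta_\Omega$, see [Si].

The maximal perimeter $L_n=-n\beta_\Omega(1/n)$ of an inscribed $n$-gon has an asymptotic expansion
$$L_n\sim \ell_0+\sum_{k\ge1}\ell_k n^{-2k}.$$
Its coefficients are the *Marvizi–Melrose invariants* [MM]. They are integrals of local expressions in the curvature, and they form the jet of $\beta_\Omega$ at $0$. One may ask, with less and less data, whether $\Omega$ is determined by

1. the function $\beta_\Omega$;
2. its restriction to a positive measure set of KAM rotation numbers;
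3. its Marvizi–Melrose invariants.

See [So, FKT] for these and related questions. For smooth tables Question 3 has a negative answer, by Buhovsky and Kaloshin [BK]. For analytic tables, Fierobe, Kaloshin and Trujillo [FKT] recently proved that the data of Question 2 determine $\beta_\Omega$ at all small Diophantine numbers, and hence the data of Question 3. They ask whether such data determine the whole function $\beta$. Their paper is our starting point.

The known results on Question 1 are of a different kind. De Simoi, Kaloshin and Wei [DKW] exclude isospectral deformations of axially symmetric tables close to a disk. Huang, Kaloshin and Sorrentino [HKS] recover the Lyapunov exponents of maximizing periodic orbits of generic tables. For analytic tables with the symmetries of an ellipse, Colin de Verdière [CdV] showed that the Birkhoff normal form of an axis determines the table, and deduced rigidity under deformations. Determination in this symmetry class was proved by Zelditch [Ze] for the Laplace spectrum, and by De Simoi, Kaloshin and Leguil [DKL] for the marked length spectrum of *dispersing* billiards, in both cases under non-degeneracy assumptions.

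In this paper we answer all three questions positively for analytic convex tables with the symmetries of an ellipse, a single direction of minimal width and a non-resonant minor axis (Theorem 3.1). The competing table must have the same symmetries and a single direction of minimal width. We do not treat resonant tables, for which we recover only the length of the minor axis and the curvature at its ends.

The minor axis is not a maximizing orbit, and it lies far from the boundary of the phase cylinder. We reach it through complex rotation numbers. Put $q=e^{2\pi i\omega}$. We show that the Marvizi–Melrose series has a sum which continues analytically from $q=1$ along the whole segment $-1<q<1$ (Theorem 3.2). The asymptotic expansion of this continuation at $q=-1$ contains the Birkhoff normal form of the minor axis.

KAM curves and $\beta$-functions with complex rotation numbers were constructed by perturbative methods in [CMS, CMSS, FKT, He]. Related ideas are Arnold's complex rotation numbers [BG] and complex eikonals [MT]. Our continuation is global because it reduces to an obstacle problem, by a change of unknown in the spirit of Baiocchi [Ba].

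## 2. Preliminaries

### 2.1. Ovals and the billiard map

An *oval* is a bounded planar domain whose boundary is smooth and has positive curvature. Let $n_\psi=(\cos\psi,\sin\psi)$ and $t_\psi=(-\sin\psi,\cos\psi)$. If $h$ is the support function, the boundary point with normal $n_\psi$ is $\gamma=hn_\psi+h't_\psi$. The radius of curvature is $r=h+h''>0$.

The oval is *doubly symmetric* if it has two orthogonal axes of symmetry. We take them as coordinate axes, so that $h$ is even and $\pi$-periodic and the width is $2h$.

An oriented line with direction $t_\varphi$ and equation $X\cdot n_\varphi=p$ has coordinates $(\varphi,p)$. As in [BM], the billiard map sends $(\varphi^-,p^-)$ to $(\varphi^+,p^+)$, where
$$\varphi^\pm=\psi\pm\delta,\qquad p^\pm=h(\psi)\cos\delta\pm h'(\psi)\sin\delta. \tag{2.1}$$
Mather's function is continuous, and $-n\beta(m/n)$ is the maximal length of an inscribed polygon with $n$ vertices and winding number $m$.

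### 2.2. The minor axis

**Definition 2.1.** $\mathcal D$ is the class of analytic doubly symmetric ovals whose width is minimal in exactly one direction.

By symmetry this direction is an axis, the *minor axis*. We place it at $\psi=0$ and write $b=\min h=h(0)$. Define $\alpha\in[0,\pi)$ by
$$\tan^2\frac\alpha2=\frac{h''(0)}{b},\qquad\text{that is,}\qquad \cos\alpha=\frac{2b}{r(0)}-1 .$$
We call $\Omega$ *non-resonant* if $\alpha/\pi$ is irrational.

The class $\mathcal D$ contains every analytic doubly symmetric oval with exactly four vertices. Indeed, if $r'<0$ on $(0,\pi/2)$, then $h'>0$ there by the maximum principle for $(h')''+h'=r'$.

In (2.1) put $\delta=\pi/2+i\eta$, shift $\varphi^\pm$ by $\mp\pi/2$ and multiply $p^\pm$ by $i$. We obtain
$$\varphi^\pm=\psi\pm i\eta,\qquad p^\pm=h(\psi)\sinh\eta\pm ih'(\psi)\cosh\eta. \tag{2.2}$$
These relations define a holomorphic germ $f:(\varphi^-,p^-)\mapsto(\varphi^+,p^+)$ fixing $0$. It is the billiard map near the minor axis, followed by the half-turn.

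In the variables $(\varphi,P)=(\varphi,-ip)$ the map $f$ is real and area-preserving, with generating function
$$2h\Big(\frac{\varphi^++\varphi^-}2\Big)\cos\frac{\varphi^+-\varphi^-}2 .$$
It is reversed by both coordinate reflections, and $Df(0)$ has eigenvalues $e^{\pm i\alpha}$.

For $\alpha>0$ we use the formal Birkhoff normal form, resonant or not, obtained by transformations commuting with both reflections (see [SM, Se]). Such transformations are real in $(\varphi,p)$ as well as in $(\varphi,P)$. Thus there is a real formal map $\Psi:(z,w)\mapsto(\varphi,p)$, with $d\varphi\wedge dp=dz\wedge dw$ and $\varphi=k_0(z-w)+\cdots$, $k_0>0$, such that
$$\Psi^{-1}f\Psi=\exp(iX_0)\exp(iX_1),\qquad X_0=\alpha(z\partial_z-w\partial_w). \tag{2.3}$$
Here $X_1$ is a real formal Hamiltonian vector field without linear part, invariant under $\exp(iX_0)$. The involution $J(z,w)=(w,z)$ reverses $X_1$, and $\Psi J=R\Psi$ where $R(\varphi,p)=(-\varphi,p)$.

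In the non-resonant case
$$X_1=\tau(zw)(z\partial_z-w\partial_w),\qquad\tau(0)=0,$$
and the coefficients of the series $\tau$ are the Birkhoff invariants.

**Lemma 2.2** (Colin de Verdière [CdV]). *A non-resonant $\Omega\in\mathcal D$ is determined by $b$, $\alpha$ and $\tau$.*

*Proof.* The numbers $b,\alpha$ give $h(0)$ and $h''(0)$. Suppose $\tilde h-h=c\psi^{2k}+\cdots$ with $c\neq0$ and $k\ge2$. Up to order $2k-1$, the two maps differ by the time-one map of the Hamiltonian $\pm2c\psi^{2k}$, where $\psi$ is a nonzero real linear form in $(\varphi,P)$. The normalized Hamiltonians then differ in degree $2k$ by the average of this function over the invariant ellipses of $Df(0)$. This average is nonzero, so $\tilde\tau\ne\tau$. ∎

### 2.3. Complex invariant curves

Let $\Omega$ be analytic and doubly symmetric. Denote by $H^k$ the Sobolev space of real $\pi$-periodic functions and by $\langle\cdot\rangle$ the mean. For $-1<q<1$ set
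$$\mathcal H_qe^{ik\theta}=i\,\mathrm{sgn}(k)\frac{1-q^{|k|}}{1+q^{|k|}}e^{ik\theta}\quad(k\in2\mathbb Z),\qquad \mathcal A_q=\{\xi+i\mathcal H_q\xi:\xi\in H^2\}.$$

If $|q|=e^{-2\sigma}$, the multiplier of $\mathcal H_q$ is $i\tanh k\sigma$. Then $\mathcal A_q$ consists of the traces on $\operatorname{Im}\theta=\sigma$ of periodic functions holomorphic in $|\operatorname{Im}\theta|<\sigma$ and real on $\mathbb R$. The space $\mathcal A_0$ consists of the traces of functions holomorphic in $\operatorname{Im}\theta<0$ with a real limit at $-i\infty$. In both cases $\mathcal A_q$ is a real algebra, in which the elements with positive real part are invertible.

For odd $u\in H^2$ write $\psi=\theta+u$, $v=\mathcal H_qu$ and $c_q(v)=e^v-qe^{-v}$. The expression
$$\mathcal F(q,u)=h'(\psi)c_q(v)-\mathcal H_q\big[h(\psi)c_q'(v)\big]$$
is again an odd function in $H^2$, and it depends analytically on $(q,u)$.

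**Definition 2.3.** A *leaf* with parameter $q$ is an odd $u\in H^2$ such that $\mathcal F(q,u)=0$, $\psi'>0$ and $c_q(v)>0$. Its *action* is $\langle h(\psi)c_q(v)\rangle$.

For $q\ne0$ put $\eta=\sigma+v$, and let $c=\sinh$ if $q>0$ and $c=\cosh$ if $q<0$. Then $c_q(v)=2e^{-\sigma}c(\eta)$. A leaf is therefore a pair $(\varphi,p)$, holomorphic in $|\operatorname{Im}\theta|<\sigma$ and real on $\mathbb R$, with $\varphi$ odd and $\varphi-\theta$, $p$ periodic, whose traces on $\operatorname{Im}\theta=\sigma$ satisfy
$$\varphi=\psi+i\eta,\qquad p=h(\psi)c'(\eta)+ih'(\psi)c(\eta),\qquad \psi'>0,\quad\eta>0. \tag{2.4}$$
Comparison with (2.1) and (2.2) shows that leaves are complex invariant curves of the billiard, with rotation number $i\sigma/\pi$ or $\frac12+i\sigma/\pi$.

## 3. Main results

**Theorem 3.1.** *Let $\Omega,\tilde\Omega\in\mathcal D$, with $\Omega$ non-resonant. If $\Omega$ and $\tilde\Omega$ have the same Marvizi–Melrose invariants, then they are isometric.*

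Non-resonance excludes only countably many values of the single number $b/r(0)$. The proof rests on the following continuation theorem, which needs no non-degeneracy assumption.

**Theorem 3.2.** *Let $\Omega$ be any analytic doubly symmetric oval. For each $q\in(-1,1)$ there is exactly one leaf, and its action $F(q)$ is real analytic on $(-1,1)$. The function*
$$-ie^{-i\pi\omega}F(e^{2\pi i\omega}),\qquad\omega\in i\mathbb R_{>0},$$
*has the same asymptotic series at $0$ as $\beta_\Omega$. The Marvizi–Melrose invariants determine $F$, and $F$ determines the minimal width of $\Omega$.*

**Corollary 3.3.** *Let $\Omega,\tilde\Omega\in\mathcal D$, with $\Omega$ non-resonant. Each of the following conditions implies that they are isometric.*

1. *Their $\beta$-functions agree on a sequence of positive numbers tending to $0$. This holds in particular if their marked length spectra agree.*
2. *Their $\beta$-functions agree on a positive measure subset of $D\cap(0,\varrho)$, where $D$ is a Diophantine set and $\varrho>0$ is the corresponding threshold of [FKT].*

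*Proof.* By Proposition 4.1 below, $\beta$ has an asymptotic power series at $0$. So condition 1 gives equality of the Marvizi–Melrose invariants. Under condition 2, the theorem of [FKT] says that the two functions agree on all of $D\cap(0,\varrho)$, a set which accumulates at $0$. ∎

*Remark.* Zhou [Zh] has shown that the Marvizi–Melrose invariants of an oval detect analyticity and are determined by the Dirichlet spectrum. Hence in Theorem 3.1 the competitor need only be assumed smooth, and the invariants may be replaced by the Dirichlet spectrum.

## 4. Proof of the main results

The proof has three parts, which concern the point $q=1$, the segment $(-1,1)$ and the point $q=-1$. In the first two, $\Omega$ is any analytic doubly symmetric oval and $b=\min h$.

**Proposition 4.1.** *As $\omega\to0^+$, the function $-\beta_\Omega$ has an asymptotic series $\sum b_j\omega^j$. There is a holomorphic function $B$ with the same asymptotic series on a horodisc $\{\operatorname{Im}(-1/\omega)>R_0\}$, with the following properties.*

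1. *Two ovals with the same Marvizi–Melrose invariants have the same $B$.*
2. *For small $\sigma>0$ there is a leaf with parameter $e^{-2\sigma}$ and action $-ie^{-\sigma}B(i\sigma/\pi)$.*

**Proposition 4.2.** *For each $q\in(-1,1)$ there is exactly one leaf, and it depends analytically on $q$. Put*
$$M(\sigma)=\tfrac12e^\sigma F(-e^{-2\sigma}),\qquad\varepsilon=\sigma M'(\sigma)-M(\sigma)+b,\qquad T=\frac{\pi}{2\sigma}.$$
*Then $\varepsilon>0$, and $\varepsilon\to0$ as $T\to\infty$. For some $c_0>0$ and all large $T$,*
$$T\ge c_0\int_0^\pi\frac{d\psi}{\sqrt{h(\psi)-b+\varepsilon}}. \tag{4.1}$$

**Proposition 4.3.** *Let $\Omega\in\mathcal D$ with $\alpha>0$. As $T\to\infty$, the function $\varepsilon$ has an asymptotic expansion $\sum_\nu e^{-\nu T}P_\nu(T)$, with $\nu\to\infty$ and polynomials $P_\nu$. Its leading term is $Ce^{-\alpha T}$ with $C>0$.*

*If $\Omega$ is non-resonant, the subseries $\varepsilon^\flat$ of terms with $\nu\in\alpha\mathbb Q$ satisfies*
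$$\log(\varepsilon^\flat e^{\alpha T})=\Theta(\varepsilon^\flat)-T\,\tau\big(\iota(\varepsilon^\flat)\big). \tag{4.2}$$
*Here $\Theta$ is a formal power series with constant coefficients, and $\iota$ is the inverse of the series $I\mapsto\frac12\int_0^I(\alpha+\tau)$.*

*Proof of Theorem 3.2.* By Propositions 4.1 and 4.2, $F$ is analytic on $(-1,1)$, and $B(\omega)=ie^{-i\pi\omega}F(e^{2\pi i\omega})$ for small $\omega\in i\mathbb R_{>0}$. So the invariants determine $F$ near $1$, and hence everywhere. Finally $b=\lim_{\sigma\to0}(M-\sigma M')$. ∎

*Proof of Theorem 3.1.* By Theorem 3.2 the two ovals have the same $b$ and the same function $\varepsilon(T)$. By Proposition 4.3 applied to $\Omega$, we have $\varepsilon\sim Ce^{-\alpha T}$.

If $\tilde\alpha=0$, then $\tilde h-b=O(\psi^4)$. Then (4.1) gives $T\ge c\varepsilon^{-1/4}$, a contradiction. So Proposition 4.3 applies to $\tilde\Omega$ too, and $\tilde\alpha=\alpha$.

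The series $\varepsilon^\flat$ is therefore common to both ovals. Subtracting the two relations (4.2) gives
$$(\Theta-\tilde\Theta)(\varepsilon^\flat)=T\,(\tau\circ\iota-\tilde\tau\circ\tilde\iota)(\varepsilon^\flat).$$
If the two sides were nonzero, the left one would start with a constant multiple of some $e^{-j\alpha T}$, and the right one with a constant multiple of some $Te^{-k\alpha T}$. This is impossible, so $\tau\circ\iota=\tilde\tau\circ\tilde\iota$.

Since $\iota'=2/(\alpha+\tau\circ\iota)$, we get $\iota=\tilde\iota$ and then $\tau=\tilde\tau$. Lemma 2.2 concludes the proof. ∎

It remains to prove the three propositions.

## 5. Summation – Proof of Proposition 4.1

We compare an exact solution on a horodisc with Fourier truncations defined on full discs around $0$. Exponential estimates of this kind near the boundary were obtained by another method in [MRT].

*The invariance equation.* Parametrize the boundary by Lazutkin's coordinate $x=\mathrm{const}\int_0^\psi r^{1/3}$, of period $1$. Let $X(x,\delta)$ be the second boundary point on the line through the point $x$ making the angle $\delta$ with the tangent. This function is analytic near $\delta=0$, and $\partial_\delta X>0$.

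Three consecutive impacts are $x$ and $x_\pm=X(x,\pm\delta)$. The odd function $d=x_+-x_-$ of $\delta$ can be used as a coordinate in place of $\delta$. The second difference is even in $\delta$, and it is $O(\delta^4)$ by [La]. So the reflection law reads
$$x_+-2x+x_-=d^4g(x,d). \tag{5.1}$$
Here $g$ is real analytic and even in $d$. By symmetry it is odd and $\frac12$-periodic in $x$.

We look for $x(\theta)=\theta+\lambda U(\theta)$ solving (5.1) with $x_\pm=x(\theta\pm\omega)$. The unknown $U$ is odd and $\frac12$-periodic, and $\lambda,\mu$ act on $e^{2\pi ik\theta}$, $k\ne0$, by the multipliers
$$\lambda_k=-\frac{\omega^2}{4\sin^2\pi k\omega},\qquad\mu_k=-i\omega\cot\pi k\omega .$$
The second difference of $x$ is $\omega^2U$, and $d=\omega(2+\mu U)$. Equation (5.1) becomes
$$U=\omega^2(2+\mu U)^4\,g\big(\theta+\lambda U,\ \omega(2+\mu U)\big). \tag{5.2}$$

For $|\omega|\le1$ the multipliers are uniformly bounded as soon as $\operatorname{dist}(k\omega,\mathbb Z)\ge|\omega|$. This holds in two situations:

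- for all $k\neq0$ if $\operatorname{Im}(-1/\omega)\ge1$, because $|k\omega-m|=|\omega|\,|k-m/\omega|$;
- for $0<|k|\le n$ if $|\omega|\le1/(2n)$.

Use the algebra norms $\|U\|_\rho=\sum|U_k|e^{2\pi\rho|k|}$, with $\rho$ small. For small $\omega$ the right side of (5.2) preserves a small ball of odd functions for $\|\cdot\|_{2\rho}$. It is a contraction there for both $\|\cdot\|_{2\rho}$ and $\|\cdot\|_\rho$.

We obtain a solution $U=O(\omega^2)$, holomorphic in $\omega$ on a horodisc. For large $n$ we also obtain a solution $U_n=O(\omega^2)$ of the equation truncated to $|k|\le n$, holomorphic for $|\omega|\le1/(2n)$. The truncation error is $O(e^{-cn})$ in $\|\cdot\|_\rho$, with $c=2\pi\rho$. Hence $U-U_n$ and $U_{n+1}-U_n$ are $O(e^{-cn})$ wherever they are defined.

Let $S(x,x')$ be the chord length for $x<x'<x+1$, continued analytically across the diagonal. Define
$$B(\omega)=\int_0^1S\big(x(\theta),x(\theta+\omega)\big)\,d\theta,\qquad x(\theta+\omega)=x(\theta)+\tfrac\omega2(2+\mu U+\omega U),$$
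and define $B_n$ from $U_n$ in the same way. These functions are holomorphic and uniformly bounded, and
$$|B-B_n|\le Ce^{-cn},\qquad|B_{n+1}-B_n|\le Ce^{-cn}. \tag{5.3}$$

By Cauchy's estimates the Taylor coefficients $b_{j,n}$ of $B_n$ converge to limits $b_j$, with
$$|b_j-b_{j,n}|\le C\sum_{m\ge n}e^{-cm}(2m+2)^j\le Ce^{-cn}(2n+2)^j\qquad(j\le cn/2). \tag{5.4}$$
From now on let $n=\lfloor1/(4|\omega|)\rfloor-1$. For $m<n$, the Taylor remainder of order $N$ of $B_{m+1}-B_m$ is at most $Ce^{-cm}((2m+2)|\omega|)^N$. Summing over $m$ and using (5.4), we see that $B_n(\omega)$ has the asymptotic series $\sum b_j\omega^j$. By (5.3), so does $B(\omega)$.

*Real rotation numbers.* Let $\omega>0$ be small. Let $x_n$ be the real diffeomorphism given by $U_n$, and put
$$\tilde S(\theta,\theta')=S(x_n(\theta),x_n(\theta')),\qquad P(\theta)=\partial_2\tilde S(\theta-\omega,\theta).$$
Since $\partial_1\partial_2\tilde S>0$, the function $\theta'\mapsto\tilde S(\theta,\theta')-\int_\theta^{\theta'}P$ attains its maximum over $[\theta,\theta+1]$ at $\theta+\omega$. Call this maximum $a(\theta)$. Then
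$$a'(\theta)=\partial_1\tilde S(\theta,\theta+\omega)+\partial_2\tilde S(\theta-\omega,\theta)=O(e^{-cn}),$$
because $x_n$ satisfies the reflection law up to this error.

Let $\omega=m/N$. Every inscribed polygon with $N$ vertices and winding number $m$ has length at most $m\int_0^1P+N\max a$. The polygon $\theta_j=j\omega$ has length at least $m\int_0^1P+N\min a$. Since $B_n=\omega\int_0^1P+\int_0^1a$, we get
$$-\beta(\omega)=B_n(\omega)+O(e^{-cn}).$$
This extends to irrational $\omega$ by continuity. Thus $-\beta\sim\sum b_j\omega^j$, and knowing the $b_j$ is the same as knowing the Marvizi–Melrose invariants.

*Uniqueness of the sum.* Suppose two ovals have the same $b_j$. Estimate the Taylor coefficients of $B_n-\tilde B_n$ by (5.4) for $j\le cn/2$, and by $C(2n)^j$ for larger $j$. With (5.3) this gives $|B-\tilde B|\le Ce^{-c'/|\omega|}$ on a horodisc.

In the variable $\zeta=-1/\omega$, the difference is holomorphic in a half-plane and is $O(e^{-c'|\zeta|})$. It vanishes identically, since the logarithm of the modulus of a nonzero bounded holomorphic function is Poisson integrable on the boundary.

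*Imaginary rotation numbers.* Let $\omega=i\sigma/\pi$ be small. Then (5.2) preserves real functions. For real $\theta$, the function $x(\theta)$ is thus real and increasing, and $\delta=i\eta$ with $\eta>0$.

The coordinates $(\varphi,p)$ of the line through the points $x(\theta\pm\omega/2)$ are holomorphic in $\theta$ and real on $\mathbb R$. By (2.1), after rescaling $\theta$ by $2\pi$, they satisfy (2.4) with $c=\sinh$. So they form a leaf.

Write the length of a chord as the scalar product of $t_\varphi$ with the difference of its endpoints, and shift the contour of integration. This gives
$$B=\int_0^1\gamma\cdot(t_{\psi-\delta}-t_{\psi+\delta})\,d\theta=2i\langle h(\psi)\sinh\eta\rangle,$$
which is $ie^\sigma$ times the action. ∎

## 6. The obstacle problem – Proof of Proposition 4.2

### 6.1. The linearized equation

We invert $D_u\mathcal F$ by factoring out the tangent vector of the curve, as is usual in KAM theory [LM].

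**Lemma 6.1.** *Let $u$ be smooth and odd, with $\psi'>0$, $c_q(v)>0$ and $|v|\le C_0$. Put $e=\mathcal F(q,u)$. There is an operator $\mathcal G$ on odd $H^2$ functions such that*
$$\|\mathcal G\|\le K,\qquad\|D_u\mathcal F\,\mathcal G-\mathrm{id}\|\le K\|e\|_{H^3}.$$
*For fixed $C_0$, the bound $K$ is polynomial in $\|u\|_{H^3}$, $(1-|q|)^{-1}$, $1/\min\psi'$ and $1/\min c_q(v)$. If $e=0$, then $D_u\mathcal F$ is invertible.*

*Proof.* Let $\Phi=\psi+iv$ and $G=h(\psi)c_q'(v)+ih'(\psi)c_q(v)$, so that $G-ie\in\mathcal A_q$. Since $c_q''=c_q$, we have $\partial G/\partial\bar\Phi=\frac i2rc_q$.

The function $\Phi'$ is invertible in $\mathcal A_q$. So a variation $\xi$ of $u$ can be written as $\xi+i\mathcal H_q\xi=\Phi'\Xi$, where $\Xi\in\mathcal A_q$ has odd real part. The corresponding variation of $G$ satisfies
$$\Phi'(\delta G-G'\Xi)=m\operatorname{Im}\Xi,\qquad m=r(\psi)c_q(v)|\Phi'|^2>0. \tag{6.1}$$

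The equation $D_u\mathcal F\,\xi=g$ means that $\delta G-ig\in\mathcal A_q$. If $e=0$, then $G'\Xi\in\mathcal A_q$, and the equation is equivalent to $m\operatorname{Im}\Xi-ig\Phi'\in\mathcal A_q$. This says
$$\mathcal H_q\big(m\operatorname{Im}\Xi+gv'\big)=-g\psi'. \tag{6.2}$$
The right side is odd, so (6.2) determines the even function $m\operatorname{Im}\Xi$ up to a constant. The condition $\langle\operatorname{Im}\Xi\rangle=0$ fixes this constant, and $\operatorname{Im}\Xi$ determines $\Xi$. Hence $D_u\mathcal F$ is bijective.

For general $e$, define $\mathcal Gg=\xi$ by the same formulas. Then $\delta G-ig-ie'\Xi\in\mathcal A_q$. The estimates follow, because $\|\mathcal H_q\|\le1$ and $\|\mathcal H_q^{-1}\|\le2(1-|q|)^{-1}$ on functions of mean zero. ∎

By the implicit function theorem, every smooth leaf belongs to a local analytic family of leaves parametrized by $q$.

There is a smooth leaf at $q=0$. Let $\mathcal R(\zeta)=\rho\zeta+\cdots$, with $\rho>0$, map $|\zeta|>1$ conformally onto the exterior of $\Omega$. On $\zeta=e^{i\theta}$ set $\Phi=\theta-i\log(\mathcal R'/\rho)$. Then $\psi=\operatorname{Re}\Phi$ is the normal angle at the boundary point $\mathcal R=(h+ih')e^{i\psi}$, so $\psi'>0$. Moreover
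$$G=\mathcal Re^{-i\Phi}=\frac{\rho\,\mathcal R}{\zeta\mathcal R'}\in\mathcal A_0 .$$

It is the only leaf at $q=0$. Indeed, for any such leaf, $Ge^{i\Phi}$ parametrizes $\partial\Omega$ homeomorphically. It extends holomorphically to $|\zeta|>1$, with a simple pole of positive coefficient at infinity, so it equals $\mathcal R$.

### 6.2. Leaves are free boundaries

Fix $c=\sinh$ or $c=\cosh$. On the half-cylinder $\{(\psi,\eta)\in\mathbb R/\pi\mathbb Z\times(0,\infty)\}$ let $O=h(\psi)c(\eta)$. Then $\Delta O=r(\psi)c(\eta)>0$. For $t>t_*:=-b\,c(0)$ consider the obstacle problem
$$\Delta W=r(\psi)c(\eta)\mathbf 1_{\{W>0\}},\qquad W\ge0,\qquad W|_{\eta=0}=g:=c(0)h+t, \tag{6.3}$$
with $W$ of compact support. We use the following classical facts, see [Fr].

- There is a unique solution $W_t$, and it increases with $t$. It lies in $W^{2,p}$ for all $p<\infty$, uniformly for bounded $t$.
- Near a free boundary point at which $\{W=0\}$ has positive density, the free boundary is a $C^1$ curve and $W$ is $C^2$ up to it [Ca]. Since $rc$ is positive and analytic, this curve is then analytic [KN].

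**Lemma 6.2.** *For a leaf with $q\neq0$, the set $D=\varphi(\{0<\operatorname{Im}\theta<\sigma\})$ equals $\{W_t>0\}$, where, for any real $\theta$,*
$$t=\operatorname{Im}\int_\theta^{\theta+i\sigma}p\,d\varphi-O\big(\psi(\theta),\eta(\theta)\big). \tag{6.4}$$

*Proof.* Since $\operatorname{Re}\varphi'>0$ on the boundary of the strip, $\varphi$ is univalent and $D$ is the region under a graph. On $D$ let $\Lambda=\operatorname{Im}\int p\,d\varphi$, the integral starting on the real axis. This function is harmonic, vanishes at $\eta=0$, and satisfies $\Lambda_\eta+i\Lambda_\psi=p$.

Condition (2.4) says that $\nabla\Lambda=\nabla O$ on the top boundary of $D$. So (6.4) does not depend on $\theta$, and $W=O-\Lambda+t$ vanishes there together with its gradient. Extend $W$ by zero.

It remains to check that $W>0$ in $D$ and on the bottom boundary. The function $V=W_\eta$ satisfies $\Delta V=rc'>0$ and vanishes on the top. On the bottom $V_\eta=c(0)h\ge0$, so by Hopf's lemma its maximum is not attained there. Hence $V<0$ in $D$, which gives the claim. ∎

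**Lemma 6.3.** *For $t>t_*$, the function $W_t$ is nonincreasing in the directions $(\lambda,1)$ with $|\lambda|\le\lambda_0$, where $\lambda_0>0$ is uniform for bounded $t$. The set $\{W_t>0\}$ comes from an analytic leaf.*

*Proof.* Let $V=W_\eta+\lambda W_\psi+\mu W$. If $c=\sinh$, take $\mu=0$ and $\lambda_0\max|r'/r|\le1$. If $c=\cosh$, take $\mu=\lambda_0\max|r'/r|$. In both cases
$$\Delta V=rc'+(\lambda r'+\mu r)c\ge0\quad\text{in }\{W>0\},$$
and $V=0$ on the free boundary.

A positive maximum of $V$ would thus be attained on the bottom, where $W$ is smooth. At that point $V_\psi=0$, and $V_\eta<0$ by Hopf's lemma. But on the bottom
$$V_\eta-\lambda V_\psi=r\,c(0)-(1+\lambda^2)g''+\mu(V-2\lambda g'-\mu g).$$
For $c=\sinh$ this is zero. For $c=\cosh$ it is at least $h-O(\lambda_0^2)>0$ at the maximum point. Both cases are contradictory, so $V\le0$. This proves the monotonicity.

It follows that $\{W>0\}=\{0<\eta<H_t(\psi)\}$, where $H_t$ is positive, even and $\lambda_0^{-1}$-Lipschitz. By the facts recalled above, $H_t$ is analytic.

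The harmonic function $\Lambda=O+t-W$ vanishes on the bottom. By reflection, $p=\Lambda_\eta+i\Lambda_\psi$ is holomorphic in $\{|\eta|<H_t(\psi)\}$ and real on $\mathbb R$. Map a strip $|\operatorname{Im}\theta|<\sigma$ conformally onto this domain by an odd real map $\varphi$ commuting with the translation by $\pi$. Then $(\varphi,p\circ\varphi)$ satisfies (2.4). ∎

### 6.3. End of the proof

*Uniqueness.* By Lemma 6.2, two leaves with the same $q\ne0$ give nested annuli with the same modulus. These annuli coincide, and so do the leaves.

*Existence.* For each choice of $c$, Lemma 6.3 defines a function $t\mapsto q(t)$. Near each of its values, Lemma 6.1 and (6.4) provide a continuous right inverse, which is injective and hence open. So $q(t)$ is continuous, and its image is an interval. This interval contains all small $q$ of the appropriate sign, thanks to the family through $q=0$.

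We show that $\sigma\to0$ as $t\to t_*$. By Lemma 6.3, above each point $(\psi,0)$ the set $\{W>0\}$ contains a disc of radius comparable to $H_t(\psi)$ on which $W\le g(\psi)$. On this disc $\Delta W=rc$. Since $\min g\to0$, it follows that $\min H_t\to0$. For $c=\cosh$ it also follows that $H_t\le C\sqrt g$.

The function $\operatorname{Im}\varphi^{-1}/\sigma$ has Dirichlet integral $\pi/\sigma$ on $D$, and it goes from $0$ to $1$ along each vertical segment. Therefore
$$\frac\pi\sigma\ge\int_0^\pi\frac{d\psi}{H_t(\psi)}.$$
With the uniform Lipschitz bound this gives $\sigma\to0$, and it also proves (4.1).

So $t\mapsto\sigma$ is an increasing homeomorphism of $(t_*,\infty)$ onto $(0,\infty)$. Leaves therefore exist for all $q$. By uniqueness and Lemma 6.1 they depend analytically on $q$.

*The value of $t$.* Let $q<0$, so that $M=\langle O(\psi,\eta)\rangle$. The mean $A=\langle p\varphi'\rangle$ is the same on all horizontal lines, and it is real. Averaging (6.4) gives $t=\sigma A-M$.

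Let a dot denote $\partial_\sigma$ at fixed $\theta$. By (2.4),
$$M'=\big\langle\operatorname{Im}\,p(\dot\varphi+i\varphi')\big\rangle=A,$$
because $p\dot\varphi$ is periodic, holomorphic and real on $\mathbb R$. Thus $\varepsilon=t-t_*$, which is positive and tends to $0$ with $\sigma$. ∎

## 7. Pinching at the minor axis – Proof of Proposition 4.3

As $T\to\infty$, the leaves behave like periodic orbits approaching a homoclinic loop. We expand them by a matching argument, in the spirit of Lin's method [Li].

Use the variable $s=(\theta-\pi/2)/(2\sigma)$, and write $\xi^\pm(s)=\xi(s\pm i/2)$. For $Z=(\varphi,p)$ put
$$\psi=\frac{\varphi^++\varphi^-}2,\qquad\eta=\frac{\varphi^+-\varphi^-}{2i},\qquad E^\pm(Z)=p^\pm-h(\psi)\sinh\eta\mp ih'(\psi)\cosh\eta .$$
Call $Z$ *symmetric* if it is real on $\mathbb R$ and $Z(-s)=(\pi-\varphi(s),p(s))$. The leaf with $q=-e^{-\pi/T}$ is a symmetric solution of $E(Z)=0$ with $Z(s+T)=Z(s)+(\pi,0)$. Near the origin, $E(Z)=0$ means $Z^+=f(Z^-)$.

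For small $d>0$ let
$$\Pi=\{|\operatorname{Im}s|<\tfrac12+d\},\qquad\Pi'=\{|\operatorname{Im}s|<d\}.$$
Unknowns are defined on $\Pi$, and equations hold on $\Pi'$. In estimates, $e^{\kappa s}$ stands for its modulus.

A holomorphic function on one of these strips is *of class $\mathcal P$* if it is bounded where $\operatorname{Re}s$ is bounded, and has a uniform asymptotic expansion at each end. At $\operatorname{Re}s\to-\infty$ the expansion has the form $\sum e^{\kappa s}P_\kappa(s)$, with real $\kappa\to+\infty$ and polynomials $P_\kappa$. At the other end $s$ is replaced by $-s$. "The expansion" always refers to the end $-\infty$.

### 7.1. Formal solutions near the fixed point

Let $\Sigma=\{\alpha,\,2\pi-\alpha,\,2\pi+\alpha,\dots\}$ be the set of positive elements of $\pm\alpha+2\pi\mathbb Z$. Let $\Gamma$ be the additive monoid that it generates. Put $\mathbf e_\kappa=(1,0)$ if $\kappa\equiv\alpha$ and $\mathbf e_\kappa=(0,1)$ if $\kappa\equiv-\alpha$ modulo $2\pi$.

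The formal solutions of $Q(s+i)=\exp(iX_0)Q(s)$ are
$$Q(s)=\sum_{\mu\in\Sigma}\big(x_\mu e^{\mu s}\mathbf e_\mu+y_\mu e^{-\mu s}\mathbf e_{-\mu}\big). \tag{7.1}$$
By (2.3), the series
$$Y[x,y](s)=\Psi\big(\exp(sX_1)Q(s)\big)$$
solves $Y^+=f(Y^-)$.

Give multi-indices the weight $|j|=\sum\mu j_\mu$. In $Y$, the monomial $x^jy^k$ is multiplied by $e^{(|j|-|k|)s}$ and by a polynomial in $s$. Only finitely many multi-indices have weight below a given bound. This makes all the formal substitutions below meaningful.

### 7.2. The limit curve

**Lemma 7.1.** *For small $d$, the equation $E(Z)=0$ has a symmetric solution $Z_0$ of class $\mathcal P$, with $\psi_0'>0$ and $\eta_0>0$ on $\mathbb R$. Its expansion is $Y[x^0,0]$, with $x^0_\alpha>0$. Moreover $Z_0'$ and $1/\varphi_0'$ are of class $\mathcal P$.*

*Proof.* As $t\downarrow-b$, the functions $W_t$ converge in $C^1$ to a solution $W$ of (6.3) with $g=h-b$. It has the monotonicity of Lemma 6.3. Since $g$ vanishes only on $\pi\mathbb Z$, its free boundary is a Lipschitz graph, positive and analytic over $(0,\pi)$, and vanishing at $0$ and $\pi$.

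Map $|\operatorname{Im}s|<\frac12$ conformally onto the doubled domain by $\varphi_0$, sending $-\infty,0,+\infty$ to $0,\pi/2,\pi$. Define $p_0$ as in Lemma 6.3. This gives a symmetric solution, analytic on the closed strip, with $\psi_0',\eta_0>0$.

Since $\nabla W$ and $\nabla O$ vanish at the origin, $Z_0\to0$ as $\operatorname{Re}s\to-\infty$. Near that end, the relation $Z_0^+=f(Z_0^-)$ continues $Z_0$ to $|\operatorname{Im}s|<1$. So $Z_0$ is holomorphic and bounded on $\Pi$ for small $d$.

We prove exponential decay. Near $-\infty$ we have $Z_0^+-Df(0)Z_0^-=O(|Z_0^-|^2)$. Let $N(x)$ be the supremum of $|Z_0|$ on $\Pi\cap\{\operatorname{Re}s\le x\}$. Apply Lemma A.1(i) with $\kappa=0$ to the two eigencomponents. For some $c>0$ it gives
$$N(x)\le Ce^{cx}+CN(x)^2+C\int_x^{s_0}e^{-c(y-x)}N(y)^2\,dy .$$
Since $N\to0$, the second term can be absorbed. Gronwall's inequality for $e^{-cx}N(x)$ then gives $N(x)=O(e^{cx/2})$.

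Suppose now that $Z_0$ is an exponential polynomial up to $O(e^{\kappa s})$. Then the nonlinear term is an exponential polynomial up to $O(e^{(\kappa+c/2)s})$, and Lemma A.1(iii) improves the expansion of $Z_0$. By induction $Z_0$ is of class $\mathcal P$, with positive exponents. Applying $\exp(-sX_1)\Psi^{-1}$ to its expansion gives a series (7.1) with $y=0$.

The harmonic function $\operatorname{Re}\varphi_0$ is positive in a strip of width $1$. By Harnack's inequality it is at least $ce^{\pi s}$ for real $s\le0$. All elements of $\Sigma$ other than $\alpha$ exceed $\pi$, so $x_\alpha^0>0$. The last assertion follows from Cauchy's estimates after decreasing $d$. ∎

For an ellipse with foci at distance $c$ from the centre, this solution is $\tan(\varphi_0/2)=e^{\alpha s}$, $p_0=c\sin\varphi_0$.

### 7.3. Formal deformations of the limit curve

The next lemma says that the growing modes $y$ can be prescribed freely.

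**Lemma 7.2.** *There are real power series $x_\mu(y)=x^0_\mu+\cdots$ and a symmetric formal solution*
$$Z(s;y)=Z_0(s)+\sum_{k\ne0}y^kZ_k(s)$$
*of $E(Z)=0$, with all $Z_k$ of class $\mathcal P$, whose expansion, coefficient by coefficient, is $Y[x(y),y]$.*

*Proof.* For a variation $\xi=(\delta\varphi,\delta p)$ put $\xi_1=\delta\varphi/\varphi_0'$ and $\xi_2=\varphi_0'\delta p-p_0'\delta\varphi$. The computation (6.1) gives
$$(\varphi_0')^\pm\,DE^\pm(Z_0)\xi=\xi_2^\pm-\frac m{2i}(\xi_1^+-\xi_1^-),\qquad m=r(\psi_0)\cosh\eta_0\,(\varphi_0')^+(\varphi_0')^- .$$
For small $d$ the function $1/m$ is of class $\mathcal P$.

Thus $DE(Z_0)\xi=g$ amounts to a difference equation for $\xi_2$, followed by one for $\xi_1$. By Lemma A.1 it has a solution of class $\mathcal P$ whenever $g$ is of class $\mathcal P$. If $g$ respects the symmetries, averaging makes $\xi$ respect them as well.

There are two families of symmetric solutions of the homogeneous equation.

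- For $n\ge1$, take $\xi_2=0$ and $\xi_1=\sinh2\pi ns$. The leading exponent of $\xi$ is $-(2\pi n-\alpha)$.
- For $n\ge0$, take $\xi_2=\cosh2\pi ns$ and an odd solution of $\xi_1^+-\xi_1^-=2i\xi_2^+/m$. After subtracting solutions of the first family, $\xi_1$ has leading exponent $-(2\pi n+2\alpha)$. The leading exponent of $\xi$ is then $-(2\pi n+\alpha)$.

So every element of $-\Sigma$ is the leading exponent of a symmetric homogeneous solution.

We argue by induction on the degree of $y^k$. The coefficient $Z_k$ must solve $DE(Z_0)Z_k=g_k$, where $g_k$ is determined by the lower degrees. Choose a symmetric solution. The coefficient $Y_k$ of $y^k$ in $Y[x(y),y]$ solves the same equation formally.

The difference between the expansion of $Z_k$ and $Y_k$ is therefore a formal homogeneous solution. Its leading term solves $\xi^+=Df(0)\xi^-$. So it is a real multiple of $e^{\kappa s}D\Psi(0)\mathbf e_\kappa$, with $\kappa\in\pm\Sigma$.

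If $\kappa<0$, remove this term by adding to $Z_k$ one of the solutions above. This happens finitely many times. If $\kappa>0$, remove it by adjusting the coefficient of $y^k$ in $x_\kappa(y)$, which adds a multiple of $\partial_{x_\kappa}Y[x^0,0]$ to $Y_k$. Running through $\Sigma$ in increasing order completes the step. ∎

### 7.4. Matching at the neck

We now choose $y=y(T)$ so that the formal solution is also symmetric about $s=-T/2$. We have $Y[x,y](s-T/2)=Y[x^T,y^T](s)$, where $x^T,y^T$ are the coefficients in (7.1) of $\exp(-\frac T2X_1)Q(s-\frac T2)$. Explicitly,
$$x^T_\mu=e^{-\mu T/2}\Big(x_\mu+\sum_{|j|-|k|=\mu}a_{jk}(T)x^jy^k\Big),\qquad y^T_\mu=e^{\mu T/2}\Big(y_\mu+\sum_{|k|-|j|=\mu}a_{jk}(T)x^jy^k\Big). \tag{7.2}$$
The monomials have degree at least $2$, and the $a_{jk}$ are polynomials. We impose
$$x=x(y),\qquad x_\mu^T=y_\mu^T\quad\text{for all }\mu\in\Sigma. \tag{7.3}$$

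Substitute $y_\mu=e^{-\mu T}\hat y_\mu$ and multiply the $\mu$-th equation by $e^{\mu T/2}$. It then expresses $\hat y_\mu$ as a polynomial in $T$ and in the $\hat y_{\mu'}$ with $\mu'<\mu$, plus terms carrying a factor $e^{-\nu T}$ with $0<\nu\in\Gamma$. By induction on the exponent, and for each exponent on $\mu$, there is a unique formal solution
$$\hat y_\mu=\sum_{\nu\in\Gamma}e^{-\nu T}P_{\mu,\nu}(T)$$
with polynomial coefficients.

Insert this solution in Lemma 7.2. We obtain
$$Z(s;y(T))=\sum_{\nu\in\Gamma}e^{-\nu T}Z^{(\nu)}(s,T),\qquad Y=\sum_{\kappa,\nu\in\Gamma}e^{\kappa s-\nu(s+T)}Y_{\kappa\nu}(s,T).$$
Here $Z^{(0)}=Z_0$, each $Z^{(\nu)}$ is a polynomial in $T$ with coefficients of class $\mathcal P$, and the $Y_{\kappa\nu}$ are polynomials. The terms of $Y$ with a given $\nu$ form the expansion of $e^{-\nu T}Z^{(\nu)}$.

By (7.3) and the properties of $J$, we have $Y(-T-s)=RY(s)$. This symmetry exchanges $\kappa$ and $\nu$.

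### 7.5. From formal solutions to leaves

Fix a large $N$ and let $Z^N=\sum_{\nu\le N}e^{-\nu T}Z^{(\nu)}$. For $-T\le\operatorname{Re}s\le0$, the term of index $\nu$ is $O(T^Ce^{-\nu(s+T)})$. By Taylor's formula and symmetry,
$$E(Z^N)=O(T^Ce^{-NT/4})\qquad\text{for }|\operatorname{Re}s|\le3T/4 .$$

For $-3T/4\le\operatorname{Re}s\le-T/4$, the function $Z^N$ agrees up to the same error with the part of $Y$ in which $\kappa,\nu\le N$. That part is symmetric about $-T/2$. Hence in this range $Z^N(s)$ and $Z^N(s+T)-(\pi,0)$ also agree up to the same error.

Glue the translates of $Z^N$ by smooth cutoffs of unit width around $\operatorname{Re}s\in T/2+T\mathbb Z$. Solve the resulting $\bar\partial$-equation on a slightly narrower periodic strip, which costs a power of $T$, and average over the symmetries. We get a symmetric holomorphic function with the periodicity of a leaf. On $|\operatorname{Re}s|\le T/2$ it is $O(T^Ce^{-NT/4})$-close to $Z^N$, together with its derivatives. Its trace defines a smooth odd $u$ such that
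$$\|u\|_{H^3}\le T^C,\qquad|v|\le C,\qquad\|\mathcal F(-e^{-\pi/T},u)\|_{H^3}\le T^Ce^{-NT/4}.$$

We need lower bounds for $\psi'$ and $\eta$. By symmetry, the $\varphi$-component of $Y_{0\alpha}$ is $-k_0x_\alpha^0$. The other terms with $\nu>0$ contribute $O\big(T^Ce^{-\alpha(s+T)}(e^{cs}+e^{-c(s+T)})\big)$ for some $c>0$. So, uniformly for $-T/2\le\operatorname{Re}s\le0$ and with one derivative,
$$\varphi=\varphi_0-k_0x^0_\alpha e^{-\alpha(s+T)}+o(e^{\alpha s})\qquad(T\to\infty).$$
For real $s\le0$ we have $\psi_0',\eta_0\ge ce^{\alpha s}$. Since $0<\alpha<\pi$, the second term contributes positively to both $\psi'$ and $\eta$. Thus $\psi',\eta\ge ce^{-\alpha T/2}$.

Lemma 6.1 now applies with $K\le e^{C_1T}$ for large $T$, where $C_1$ does not depend on $N$. For large $N$, a Neumann series gives a right inverse of $D_u\mathcal F$ of norm at most $2K$. The second derivative of $\mathcal F$ near $u$ is bounded by a power of $T$.

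The contraction principle then gives an exact solution within $O(T^Ce^{(C_1-N/4)T})$ of $u$ in $H^2$. It still satisfies $\psi',\eta>0$, so it is the unique leaf with this parameter. As $N$ is arbitrary, $Y[x^T,y^T]$ is an asymptotic expansion of the true leaf near $s=-T/2$.

### 7.6. The expansion of $\varepsilon$

By (6.4), $\varepsilon$ is the value on the leaf, recentred at $-T/2$, of the functional
$$\mathcal E(Z)=\frac1{2i}\int_{-i/2}^{i/2}p\,d\varphi-h(\psi(0))\cosh\eta(0)+b .$$
So $\varepsilon$ has the asymptotic expansion $\mathcal E(Y[x^T,y^T])$, with exponents in $\frac12\Gamma$.

Vary $\mathcal E$ along solutions of $E=0$ and integrate by parts. The boundary terms cancel by (2.2), and we are left with
$$\delta\mathcal E=\frac1{2i}\int_{-i/2}^{i/2}(d\varphi\wedge dp)(Z',\delta Z)\,ds. \tag{7.4}$$
The series $\mathcal E(Y[x,y])$ starts in degree two. By (7.4), its quadratic part in $(x_\alpha,y_\alpha)$ is $\frac\alpha2x_\alpha y_\alpha$.

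The coefficients $x_\alpha^T=y_\alpha^T$ start with $x^0_\alpha e^{-\alpha T/2}$, and all the other $x^T_\mu=y^T_\mu$ have larger exponents. Hence the leading term of $\varepsilon$ is $\frac\alpha2(x_\alpha^0)^2e^{-\alpha T}$.

Assume finally that $\alpha/\pi$ is irrational. Each exponent in $\frac12\Gamma$ is uniquely of the form $j\alpha/2+\pi n$, with integers $j$ and $n\ge0$. Therefore the operation $\flat$, which keeps the terms with $n=0$, is a ring homomorphism.

It annihilates $y_\mu$ and $x^T_\mu=y^T_\mu$ for all $\mu\ne\alpha$. In (7.2) with $\mu=\alpha$, a surviving monomial has $|k|\in\alpha\mathbb Z$, hence $|j|\in\alpha\mathbb Z$. So it involves only $x_\alpha$ and $y_\alpha$.

Apply $\flat$ to all quantities and put $I=x_\alpha y_\alpha$. Since $X_1=\tau(zw)(z\partial_z-w\partial_w)$, we get
$$x^T_\alpha=e^{-(\alpha+\tau(I))T/2}x_\alpha,\qquad y_\alpha^T=e^{(\alpha+\tau(I))T/2}y_\alpha .$$
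Now $x_\alpha$ is a power series in $y_\alpha$ with positive constant term, hence also a power series in $I$. Its coefficients do not depend on $T$. The matching condition (7.3) becomes
$$I=x_\alpha(I)^2\,e^{-(\alpha+\tau(I))T}.$$

For solutions containing only the modes $\pm\alpha$, the integrand of (7.4) equals $(\alpha+\tau(I))\,\delta I$. So $\varepsilon^\flat=\frac12\int_0^I(\alpha+\tau)$, that is, $I=\iota(\varepsilon^\flat)$. Taking logarithms gives (4.2), with
$$\Theta(\varepsilon)=\log\frac{\varepsilon\,x_\alpha(\iota(\varepsilon))^2}{\iota(\varepsilon)}.\qquad∎$$

## Appendix A. A difference equation

Let $\lambda\in\mathbb R$ and $0<d<\frac12$. We consider
$$\xi^+-e^{i\lambda}\xi^-=g,$$
where $\xi$ and $g$ are holomorphic and of at most exponential growth, on $\Pi$ and $\Pi'$ respectively. In (i) and (iii) they need only be defined for $\operatorname{Re}s<s_0$.

**Lemma A.1.**

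(i) *Let $g=O(e^{\kappa s})$ with $\kappa\notin\lambda+2\pi\mathbb Z$, and put $g^*(x)=\sup_{\operatorname{Re}s\le x}|e^{-\kappa s}g|$. For $\operatorname{Re}s\le s_0-2$, every solution is the sum of a convergent series $\sum_{n\ge n_0}a_ne^{(\lambda+2\pi n)s}$ and a function $\xi_*$ with*
$$|e^{-\kappa s}\xi_*(s)|\le C\int_{-\infty}^{s_0}e^{-c|\operatorname{Re}s-x|}g^*(x)\,dx .$$

(ii) *If $g$ is defined on all of $\Pi'$, there is a solution on all of $\Pi$.*

(iii) *If $g$ is an exponential polynomial up to $O(e^{\kappa s})$, then every solution is an exponential polynomial up to $O(e^{\kappa's})$, for each $\kappa'<\kappa$.*

*Proof.* Multiplying by $e^{-\lambda s}$, we may assume $\lambda=0$. The kernels
$$K_n(s)=\frac{i(-1)^ne^{2\pi ns}}{1+e^{2\pi s}}$$
are $i$-periodic, with residue $1/(2\pi i)$ at $\pm i/2$. By Plemelj's formula, $\int K_n(s-x)g(x)\,dx$ solves the equation along the interval of integration. It extends across $|\operatorname{Im}s|=\frac12$ by moving the contour inside $\Pi'$, and then to $\Pi$ by the equation itself.

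For (i), choose $n$ with $2\pi(n-1)<\kappa<2\pi n$ and integrate over $(-\infty,s_0-1)$. The function $e^{-\kappa s}K_n(s)$ decays exponentially at both ends, which gives the bound on $\xi_*$. The difference $\xi-\xi_*$ is $i$-periodic and of exponential growth. So it is a function of $e^{2\pi s}$ with at most a pole at $0$.

For (ii), integrate over $\mathbb R$, using $K_{-n}$ for $x<0$ and $K_n$ for $x>0$, with $n$ large. The two kernels differ by an entire periodic function, so no singularity appears at the junction.

For (iii), an exponential polynomial on the right side admits an exponential polynomial solution. Subtract it and apply (i). ∎

## References

[Ba] C. Baiocchi, Su un problema di frontiera libera connesso a questioni di idraulica, *Ann. Mat. Pura Appl.* 92 (1972).

[BG] X. Buff, N. Goncharuk, Complex rotation numbers, *J. Mod. Dyn.* 9 (2015).

[BK] L. Buhovsky, V. Kaloshin, Nonisometric domains with the same Marvizi–Melrose invariants, *Regul. Chaotic Dyn.* 23 (2018).

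[BM] M. Bialy, A. Mironov, Angular billiard and algebraic Birkhoff conjecture, *Adv. Math.* 313 (2017).

[Ca] L. Caffarelli, The regularity of free boundaries in higher dimensions, *Acta Math.* 139 (1977).

[CdV] Y. Colin de Verdière, Sur les longueurs des trajectoires périodiques d'un billard, in *Géométrie symplectique et de contact*, Hermann, 1984.

[CMS] C. Carminati, S. Marmi, D. Sauzin, There is only one KAM curve, *Nonlinearity* 27 (2014).

[CMSS] C. Carminati, S. Marmi, D. Sauzin, A. Sorrentino, On the regularity of Mather's β-function for standard-like twist maps, *Adv. Math.* 377 (2021).

[DKL] J. De Simoi, V. Kaloshin, M. Leguil, Marked length spectral determination of analytic chaotic billiards with axial symmetries, *Invent. Math.* 233 (2023).

[DKW] J. De Simoi, V. Kaloshin, Q. Wei, Dynamical spectral rigidity among $\mathbb Z_2$-symmetric strictly convex domains close to a circle, *Ann. of Math.* 186 (2017).

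[FKT] C. Fierobe, V. Kaloshin, F. Trujillo, Rigidity of Mather's β-function on a KAM set for analytic billiards-like maps and unique quasianalytic continuation, arXiv:2608.15401.

[Fr] A. Friedman, *Variational Principles and Free-Boundary Problems*, Wiley, 1982.

[GM] V. Guillemin, R. Melrose, A cohomological invariant of discrete dynamical systems, in *E. B. Christoffel*, Birkhäuser, 1981.

[He] M. Helfter, Jet rigidity of Mather's β-function and complexified KAM curves holomorphic in potential for analytic standard maps, arXiv:2609.15617.

[HKS] G. Huang, V. Kaloshin, A. Sorrentino, On the marked length spectrum of generic strictly convex billiard tables, *Duke Math. J.* 167 (2018).

[Ka] M. Kac, Can one hear the shape of a drum?, *Amer. Math. Monthly* 73 (1966).

[KN] D. Kinderlehrer, L. Nirenberg, Regularity in free boundary problems, *Ann. Scuola Norm. Sup. Pisa* 4 (1977).

[La] V. Lazutkin, The existence of caustics for a billiard problem in a convex domain, *Math. USSR Izv.* 7 (1973).

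[Li] X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, *Proc. Roy. Soc. Edinburgh A* 116 (1990).

[LM] M. Levi, J. Moser, A Lagrangian proof of the invariant curve theorem for twist mappings, *Proc. Sympos. Pure Math.* 69 (2001).

[MM] S. Marvizi, R. Melrose, Spectral invariants of convex planar regions, *J. Differential Geom.* 17 (1982).

[MRT] P. Martín, R. Ramírez-Ros, A. Tamarit-Sariol, On the length and area spectrum of analytic convex domains, *Nonlinearity* 29 (2016).

[MT] R. Magnanini, G. Talenti, On complex-valued 2D eikonals. Part four: continuation past a caustic, arXiv:0905.2690.

[Se] M. Sevryuk, *Reversible Systems*, Lecture Notes in Math. 1211, Springer, 1986.

[Si] K. F. Siburg, *The Principle of Least Action in Geometry and Dynamics*, Lecture Notes in Math. 1844, Springer, 2004.

[SM] C. L. Siegel, J. Moser, *Lectures on Celestial Mechanics*, Springer, 1971.

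[So] A. Sorrentino, Computing Mather's β-function for Birkhoff billiards, *Discrete Contin. Dyn. Syst.* 35 (2015).

[Ze] S. Zelditch, Spectral determination of analytic bi-axisymmetric plane domains, *Geom. Funct. Anal.* 10 (2000).

[Zh] J. Zhou, Boundary analyticity and the Dirichlet spectrum of strictly convex plane domains, arXiv:2612.42616.
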